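\documentclass[10pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\numberwithin{equation}{section}
\makeatletter \let\c@subsection\c@equation \makeatother
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\sm}{\wedge}
\newcommand{\Oi}{\Omega^\infty}
\newcommand{\gl}{\operatorname{gl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\wt}{\widetilde}

\title{Spherical classes in the complex bordism of $QS^0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, at every prime, the Hurewicz homomorphism from the stable homotopy groups of spheres to the complex bordism of $QS^0$ is nonzero on elements of every positive Adams--Novikov filtration. Thus the filtration bound of the Curtis conjecture has no analogue for complex bordism. For Morava $E$-homology of height $n$, the filtrations detected in infinitely many degrees are exactly $1,\dots,n$. The classes we detect are Greek letter elements. In particular, for $n\geq3$, every member of an $n$th Greek letter family built on $S/p^e$ with $e>n(n-1)/2$ is nonzero. The proof lifts an Euler factor of Hecke operators to the monochromatic layer of $E$.
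\end{abstract}

\maketitle

\section{Introduction}

A homology class of a space is spherical if it is carried by a map from a sphere. The homotopy groups of $QS^0=\Oi S$ are the stable stems, so the spherical classes of $QS^0$ record how much of stable homotopy theory a given homology theory can see. More generally, a ring spectrum $R$ and a connective spectrum $X$ determine a \textbf{Hurewicz homomorphism}
$$h_R\colon \pi_dX\to R_d(\Oi X),\qquad d>0.$$
In this paper we determine which Adams--Novikov filtrations of the stable stems are seen in infinitely many degrees, when $R$ is complex bordism or a Morava $E$-theory.

\subsection{Spherical classes and Adams filtration}

Ordinary homology sees very little. The Curtis conjecture \cite{curtis} says that the mod $2$ homology of $QS^0$ detects only the elements of Hopf or Kervaire invariant one; a proof is given in the recent preprint \cite{openai}. In particular, nothing of Adams filtration greater than $2$ is detected.

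Kuhn \cite{kuhn-hurewicz} has studied $h_R$ for general $R$, including $R=MU$. He shows that, at a prime $p$, an element of $R$-based Adams filtration $s$ has Hurewicz image in the $p^s$th stage of the augmentation ideal filtration of $R_*(\Oi X)$. For mod $p$ homology he deduces that the Hurewicz image is finite when $H^*X$ is finitely presented over the Steenrod algebra. For $R=MU$ and $X=S$ his results leave open the question which corresponds to the Curtis conjecture: is the Adams--Novikov filtration of the detected elements bounded? We answer this in the negative, and find the exact bound at each finite height.

Fix a prime $p$ and an integer $n\geq1$, and let $E$ be a Morava $E$-theory of height $n$. We always use uncompleted homology, $E_*Y=\pi_*(E\sm Y_+)$. Set
$$c=\binom n2 .$$

\begin{thm}\label{thm-main}\mbox{}
\begin{enumerate}
\item[(a)] Let $s,r\geq1$. For infinitely many $d$ there is a $p$-primary element of $\pi_dS$, of Adams--Novikov filtration exactly $s$, whose image in $MU_d(QS^0)$ has order at least $p^r$. If $s\leq n$, its image in $E_d(QS^0)$ also has order at least $p^r$.
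\item[(b)] There is an integer $d_0$, depending only on $p$ and $n$, with the following property. For every connective spectrum $X$ and every $d\geq d_0$, the map $h_E\colon\pi_dX\to E_d(\Oi X)$ kills all elements of Adams--Novikov filtration greater than $n$, and all elements which vanish in $\pi_dL_nX$.
\end{enumerate}
\end{thm}

\subsection{Greek letter elements}\label{subsec-greek}

Write $v_0=p$, and let $v_1,v_2,\dots$ be the Araki generators of $BP_*$. A \textbf{Moore tower} with exponents $e_0,\dots,e_n\geq1$ consists of spectra $F_0=S,F_1,\dots,F_{n+1}$ and cofibration sequences
$$\Sigma^{e_k|v_k|}F_k\xrightarrow{w_k}F_k\to F_{k+1},\qquad 0\leq k\leq n,$$
such that $w_k$ induces multiplication by $v_k^{e_k}$ on
$$BP_*F_k=BP_*/(v_0^{e_0},\dots,v_{k-1}^{e_{k-1}}).$$
By the periodicity theorem, Moore towers exist with $e_0$ arbitrarily large \cite{hopkins-smith}, \cite[\S4]{hovey-strickland}. The top cell of $F_n$ has dimension
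$$N=n+\sum_{i=1}^{n-1}2e_i(p^i-1).$$
The \textbf{Greek letter family} of the tower consists of the composites
$$\alpha_t\colon S^{te_n|v_n|}\to\Sigma^{te_n|v_n|}F_n\xrightarrow{w_n^t}F_n\to S^N,\qquad t\geq1,$$
where the outer maps are the inclusion of the bottom cell and the projection to the top cell.

The construction gives no reason for these composites to be essential. For the classical families with $n=1,2,3$ this was proved by Adams \cite{adams}, Smith \cite{smith}, and Miller, Ravenel and Wilson \cite{mrw}. The algebraic version of the construction can in fact give zero. For example, the first connecting homomorphism takes $v_3^p\in BP_*/(p,v_1,v_2^p)$ to $t_1^{p^3}-v_2^{p^2-p}t_1^p$, which lifts to a cocycle modulo $p$ and so is killed by the second.

\begin{thm}\label{thm-greek}
Consider a Moore tower with $e_0>c$ and $e_0\geq4$. For every $t\geq1$, the image of $\alpha_t$ in $E_*(QS^0)$ has order at least $p^{e_0-c}$. In particular, every $\alpha_t$ is nonzero.
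\end{thm}

The condition $e_0\geq4$ is automatic when $n\geq3$. There is no restriction on the prime. The theorem says nothing about towers with $e_0\leq c$, and we do not claim that the constant $c$ is optimal.

\subsection{An operation built from Hecke operators}\label{subsec-hecke}

Let $\Lambda=\Z_p^n$ and $V=\Lambda/p\Lambda$, and let $V^*$ be the character group of $V$. To each subgroup $A\subseteq V^*$, Ando \cite{ando} attaches a natural ring homomorphism
$$\psi_A\colon E^0Y\to D\otimes_{E^0}E^0Y,$$
where $D$ is the ring of Drinfeld level $p$ structures; see \S\ref{sec-characters}. The sums $T_j=\sum_{|A|=p^j}\psi_A$ are the Hecke operators, and $T_0$ is the evident inclusion. Define
$$\Theta=\sum_{j=0}^n(-1)^{n-j}p^{\binom{n-j}2}\,T_j .$$
Let $M_nE$ be the fiber of $E\to L_{n-1}E$. Let $Q_0S^0$ be the basepoint component of $QS^0$, and let $\iota\in E^0(Q_0S^0)$ be the class induced by the unit $S\to E$.

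\begin{thm}\label{thm-lift}
There is a based map $\wt\lambda\colon Q_0S^0\to\Oi M_nE$ whose underlying class $\lambda\in E^0(Q_0S^0)$ satisfies $1\otimes\lambda=\Theta(\iota)$.
\end{thm}

The group $\pi_*E$ is torsion free, so $\lambda$ is zero on positive homotopy groups. The lift $\wt\lambda$ takes values in the torsion module $\pi_*M_nE$, and it is the lift which detects Greek letter elements. When $n=1$ we have $\Theta=\psi^p-1$, and $\wt\lambda$ is a form of the complex $e$-invariant.

\subsection{Relation to the logarithm}

Rezk \cite{rezk} expresses the Bousfield--Kuhn logarithm of $E$ as $F_1\circ\log$, where
$$F_X=\sum_{j=0}^n(-1)^jp^{\binom j2}\,p^{-j}T_j\,X^j$$
is the inverse of a Hecke Euler factor. Our operation is another value of the same polynomial: $\Theta=(-1)^np^cF_{p^{2-n}}$. We use Rezk's technique of identifying an operation through its values on finite $\Lambda$-sets, by M\"obius inversion over the subgroups of $V$.

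The other ingredients also have precedents. The passage from $BV$ to $QS^0$ by compatible transfers is that of Kahn and Priddy \cite{kahn-priddy}. The description of the homology of a classifying space by local cohomology is due to Greenlees \cite{greenlees}, and the torsion in $BP_*(BV)$ was determined by Johnson and Wilson \cite{johnson-wilson}. The comparison of a spectrum of units with its localization, used for (\ref{thm-main})(b), is a weak form of a theorem of Ando, Hopkins and Rezk \cite{ahr}.

\subsection{Structure of the proof}

There are three steps.

\textit{First step.} We construct a class in $E^0BV$ which lifts to $M_nE$ (\S\ref{sec-support}). We transfer it to the symmetric groups, and identify the result by its character (\S\ref{sec-lift}). This proves (\ref{thm-lift}).

\textit{Second step.} On a high suspension of a finite complex of type $n$, all terms of $\Theta$ vanish except $\pm p^cT_0$. We check that the complex carrying $\alpha_t$ is such a suspension, even for $t=1$ (\S\ref{sec-greek}). This proves (\ref{thm-greek}).

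\textit{Third step.} We regard $h_E$ as a map to a spectrum of units, whose chromatic layers are given by the Bousfield--Kuhn functors (\S\ref{sec-units}). The proof of (\ref{thm-main}) is finished in \S\ref{subsec-proof-main}.

\subsection{Conventions}

Spectra are $p$-local, except where we form $\Oi X$ and $\gl_1$. We give $E$ its commutative ring structure and fix a $p$-typical orientation $BP\to E$. Write $\cO=E_0$, with maximal ideal $\m=(p,u_1,\dots,u_{n-1})$, where $u_i$ is the image of $v_i$ multiplied by a unit of $E_*$. Unmarked tensor products are over $\cO$.

The spectrum $M_nE$ is an $E$-module, and
$$\pi_*M_nE\cong\Sigma^{-n}E_*/(p^\infty,u_1^\infty,\dots,u_{n-1}^\infty).$$
This is an injective graded $E_*$-module.

\section{Characters and power operations}\label{sec-characters}

This section collects the known facts which we use about the $E$-cohomology of finite groups.

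\subsection{Characters}\label{subsec-characters}

Let $G$ be a finite group. Hopkins, Kuhn and Ravenel \cite{hkr} attach to each continuous homomorphism $g\colon\Lambda\to G$ a map of $\cO$-algebras $\chi_g\colon E^0BG\to D_\infty$, where $D_\infty$ is a domain flat over $\cO$. We extend $\chi_g$ linearly over $D_\infty$.

\begin{enumerate}
\item[(a)] The $\chi_g$, one for each conjugacy class of $g$, give an isomorphism
$$D_\infty[1/p]\otimes E^0BG\cong\prod D_\infty[1/p]$$
\cite[Theorem C]{hkr}. If $G$ is abelian or a symmetric group, then $E^*BG$ is finite free and concentrated in even degrees \cite{hkr}, \cite{strickland-symmetric}. In these cases an element of $D_\infty\otimes E^0BG$ is determined by its characters.

\item[(b)] Let $C$ be a finite set with commuting actions of $G$ and $V$, the action of $V$ being free. Then $EG\times_G(C/V)$ is a finite cover of $BG$, and it carries a principal $V$-bundle. For a class $z$ on $BV$ in any cohomology theory, let $\tr_C(z)$ be the class on $BG$ obtained by pulling back to this cover and transferring. For $z\in E^0BV$, the transfer formula \cite[Theorem D]{hkr} reads
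$$\chi_g(\tr_Cz)=\sum_{[y]\in(C/V)^\Lambda}\chi_{g_y}(z),$$
where $g_y\colon\Lambda\to V$ is defined by $g(\ell)y=y\,g_y(\ell)$.

\item[(c)] For a finite $G$-set $X$, let $[X]\in E^0BG$ be the transfer of $1$ along $EG\times_GX\to BG$. The same theorem gives $\chi_g[X]=|X^\Lambda|$.
\end{enumerate}

\subsection{Level structures}\label{subsec-level}

Let $x_1,\dots,x_n$ be the Euler classes of a basis of $V^*$, so that
$$E^0BV=\cO[\![x_1,\dots,x_n]\!]/([p](x_1),\dots,[p](x_n)).$$
Let $D\subset D_\infty$ be the image of the character attached to the projection $\Lambda\to V$, and write $\pi\colon E^0BV\to D$ for the resulting surjection. The ring $D$ classifies level $p$ structures. It is finite free over $\cO$, and it is a regular local ring with parameters $x_1,\dots,x_n$ \cite[\S4]{drinfeld}; see also \cite{ahs}, \cite[\S10]{rezk}.

For $a\in V^*$ let $x(a)\in D$ be the image of the Euler class of $a$. If $a\neq0$ then $x(a)\neq0$, so $x(a)$ is a root of $[p](x)/x$. Modulo $\m$ this series is a unit times $x^{p^n-1}$. Hence
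\begin{equation}\label{eq-nilpotent}
x(a)^{p^n-1}\in\m D\qquad(a\neq0).
\end{equation}

\subsection{Power operations}

For $A\subseteq V^*$, let $A^\perp\subseteq\Lambda$ be the common kernel of the characters in $A$. The action of $V$ on the set $\Lambda/A^\perp$ gives a homomorphism $V\to\Sigma_{|A|}$. The operation $\psi_A$ is the composite
$$E^0Y\xrightarrow{P_{|A|}}E^0(B\Sigma_{|A|}\times Y)\to E^0BV\otimes E^0Y\xrightarrow{\pi\otimes1}D\otimes E^0Y,$$
where $P_{|A|}$ is the total power operation. It is a natural ring homomorphism \cite{ando}, \cite[\S11]{rezk}.

\begin{lemma}\label{lemma-psi}\mbox{}
\begin{enumerate}
\item[(a)] For a finite $G$-set $X$ and $g\colon\Lambda\to G$, we have $\chi_g(\psi_A[X])=|X^{A^\perp}|$.
\item[(b)] Let $\sigma$ be a generator of $\wt E^0S^2$. Up to a unit of $D$,
$$\psi_A(\sigma)=\prod_{0\neq a\in A}x(a)\cdot\sigma .$$
\end{enumerate}
\end{lemma}

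\begin{proof}
Extended powers commute with transfers \cite{bmms}, so $P_k[X]=[X^k]$, where $X^k$ is regarded as a $\Sigma_k\times G$-set. By \S\ref{subsec-characters}(c), the character in (a) therefore counts the $\Lambda$-equivariant maps $\Lambda/A^\perp\to X$. These correspond to the points of $X^{A^\perp}$.

The external $k$th power of $\sigma$ is a Thom class for the complex permutation representation of $\Sigma_k$. Its pullback along the diagonal is $\sigma$ times the Euler class of the reduced representation, up to a unit. For $k=|A|$, the restriction of the reduced representation to $V$ is the sum of the nonzero characters in $A$. This gives (b).
\end{proof}

\section{Classes on $BV$ which lift to the monochromatic layer}\label{sec-support}

The aim of this section is the following.

\begin{prop}\label{prop-mu}
There is a reduced class $\wt\mu\in(M_nE)^0BV$ whose image $\mu\in E^0BV$ satisfies
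\begin{enumerate}
\item[(a)] $\chi_g(\mu)=0$ unless $g\colon\Lambda\to V$ is surjective, and
\item[(b)] $\sum_g\chi_g(\mu)=p^n$.
\end{enumerate}
\end{prop}

We first give a criterion for a class to lift.

\begin{lemma}\label{lemma-lifting}
Every $\mu\in E^0BV$ which is annihilated by $\ker\pi$ lifts to $(M_nE)^0BV$.
\end{lemma}

\begin{proof}
We begin by realizing $\pi$ by a map of spectra. Our basis of $V^*$ embeds $V$ in a torus $T$ of rank $n$. Let $B=E^{BT}$. This is an even commutative ring spectrum with $\pi_0B=\cO[\![x_1,\dots,x_n]\!]$.

Both $\pi_0B$ and $D$ are regular local rings, so the kernel of $\pi_0B\to D$ is generated by a regular sequence $f_1,\dots,f_n$. Each $B$-module $B/f_i$ admits a unital product \cite[\S3]{strickland-products}. Hence so does
$$\DD=B/f_1\sm_B\dots\sm_BB/f_n,$$
and $\pi_*\DD=D\otimes E_*$.

Let $K$ be the smash product over $B$ of the modules $B/[p](x_i)$. Each $[p](x_i)$ vanishes in $\pi_0\DD$, so the unit of $\DD$ extends over $B/[p](x_i)$. Multiplying these extensions gives a map $K\to\DD$. The same construction gives a map $K\to E^{BV}$, which is an isomorphism on homotopy groups. We obtain a $B$-linear map $\rho\colon E^{BV}\to\DD$ which induces $\pi$.

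Next consider the norm map
$$\Nm\colon E\sm BV_+\to E^{BV}.$$
It is $E^{BV}$-linear, the action on the source being by cap product. It is a $K(n)$-equivalence, since the Tate spectrum $E^{tV}$ is $K(n)$-acyclic \cite{greenlees-sadofsky}.

Regard $\mu$ as an $E$-linear map $E\sm BV_+\to E$. Since $E$ is $K(n)$-local, $\mu=\phi\circ\Nm$ for a unique homotopy class of $E$-linear maps $\phi\colon E^{BV}\to E$. For $z\in\ker\pi$ we have $\phi\circ z\circ\Nm=z\mu=0$, and so $\phi\circ z=0$. Thus $\pi_0\phi$ factors through $\pi$. As $E^{BV}$ and $\DD$ are finite free $E$-modules, it follows that $\phi$ factors through $\rho$. So $\mu$ factors through $\rho\circ\Nm$.

For a $B$-module $Y$, let $\Gamma Y$ be the smash product over $B$ of $Y$ with the fibers of the maps $B\to B[x_i^{-1}]$, $1\leq i\leq n$. Every element of $E_*BV$ comes from a finite skeleton, and so is killed by a power of each $x_i$. Therefore $\Gamma(E\sm BV_+)\to E\sm BV_+$ is an equivalence. By naturality, $\rho\circ\Nm$ factors through $\Gamma\DD$.

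The homotopy of $\Gamma\DD$ is a shift of $D/(x_1^\infty,\dots,x_n^\infty)\otimes E_*$. The $x_i$ generate the maximal ideal of $D$, so this module is $\m$-power torsion. Hence $v_i^{-1}\Gamma\DD=0$ for $0\leq i<n$, and $L_{n-1}\Gamma\DD=0$. It follows that the composite of $\mu$ with $E\to L_{n-1}E$ is null.
\end{proof}

\begin{proof}[Proof of (\ref{prop-mu})]
Since $D$ is finite free over the local ring $\cO$ and $1\notin\m D$, there is an $\cO$-linear map $r\colon D\to\cO$ with $r(1)=1$. Let $\tau\in E^0BV\otimes E^0BV$ be the transfer of $1$ along the diagonal $V\to V\times V$, and set
$$\mu=(1\otimes r\pi)(\tau).$$
Frobenius reciprocity gives $(z\otimes1)\tau=(1\otimes z)\tau$ for all $z\in E^0BV$. Thus $\ker\pi$ annihilates $\mu$, and by (\ref{lemma-lifting}) there is a lift $\wt\mu$.

Suppose that the image of $g$ lies in a subgroup $H\subset V$ of index $p$. By \S\ref{subsec-characters}(c), the class $[V/H]$ lies in $\ker\pi$, and $\chi_g[V/H]=p$. So $p\chi_g(\mu)=0$, which proves (a).

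The character of $\tau$ at a pair $(g,g')$ is $p^n$ if $g=g'$, and zero otherwise. So all characters of the element $\sum_g(\chi_g\otimes1)(\tau)\in D_\infty\otimes E^0BV$ equal $p^n$, and this element is the constant $p^n$. Applying $1\otimes r\pi$ proves (b).

By (a) for the trivial homomorphism, $\mu$ vanishes on the basepoint. We may therefore subtract from $\wt\mu$ its value on the basepoint without changing $\mu$.
\end{proof}

\section{Construction of the lifted operation}\label{sec-lift}

In this section we prove (\ref{thm-lift}).

\subsection{Transfer to the symmetric groups}

Let $X_m=\{1,\dots,m\}$, and let $C_m$ be the set of injections $V\to X_m$. The group $\Sigma_m$ acts on $C_m$, and $V$ acts freely by translation in the source. Define
$$\wt\lambda_m=\tr_{C_m}(\wt\mu)\in(M_nE)^0B\Sigma_m .$$

\begin{lemma}
The class $\wt\lambda_m$ restricts to $\wt\lambda_{m-1}$ on $B\Sigma_{m-1}$.
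\end{lemma}

\begin{proof}
As a $\Sigma_{m-1}\times V$-set, $C_m=C_{m-1}\amalg C'$, where $C'$ consists of the injections whose image contains $m$. The injections which send $0$ to $m$ form a $\Sigma_{m-1}$-equivariant section of $C'\to C'/V$. So the $V$-bundle associated to $C'$ is trivial. Since $\wt\mu$ is reduced, $\tr_{C'}(\wt\mu)=0$.
\end{proof}

By the Milnor sequence, the $\wt\lambda_m$ are the restrictions of a class on $B\Sigma_\infty$. It is reduced, because $C_0$ is empty. The Barratt--Priddy--Quillen map $B\Sigma_\infty\to Q_0S^0$ is a homology equivalence \cite{barratt-priddy}, so this class comes from a based map
$$\wt\lambda\colon Q_0S^0\to\Oi M_nE .$$
Write $\lambda$ and $\lambda_m$ for the underlying classes in $E$-cohomology.

\subsection{Proof of (\ref{thm-lift})}

The groups $E^{-1}B\Sigma_m$ vanish, so $E^0(Q_0S^0)=\lim E^0B\Sigma_m$. The class $\iota$ restricts to $[X_m]-m$. By \S\ref{subsec-characters}(a), it is enough to show that $\lambda_m$ and $\Theta([X_m]-m)$ have the same character at each $g\colon\Lambda\to\Sigma_m$. Write $X$ for the $\Lambda$-set defined by $g$. We show that both characters equal the number of points of $X$ whose stabilizer is exactly $p\Lambda$.

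For $\lambda_m$ we use \S\ref{subsec-characters}(b). By (\ref{prop-mu})(a), only those fixed classes $[y]\in C_m/V$ with $g_y$ surjective contribute. Every surjection $\Lambda\to V$ has kernel $p\Lambda$, so the image of such a $y$ is an orbit of $X$ with stabilizer $p\Lambda$.

Conversely, fix such an orbit and a surjection $g'\colon\Lambda\to V$. Let $\Lambda$ act on $V$ through $g'$. The equivariant bijections from $V$ to the orbit form a single class $[y]$, and $g_y=g'$. Each such orbit therefore contributes $\sum_{g'}\chi_{g'}(\mu)$. By (\ref{prop-mu})(b) this is $p^n$, the number of points in the orbit.

The M\"obius function of the lattice of subgroups of $(\Z/p)^i$ is $(-1)^ip^{\binom i2}$. By M\"obius inversion, the number of points with stabilizer exactly $p\Lambda$ is
$$\sum_{j=0}^n(-1)^{n-j}p^{\binom{n-j}2}\sum_{|A|=p^j}|X^{A^\perp}|,$$
since $A^\perp/p\Lambda$ has rank $n-j$. By (\ref{lemma-psi})(a), this is $\chi_g(\Theta[X_m])$. The same count for a trivial $\Lambda$-set gives $\Theta(m)=0$. As $\Theta$ is additive, the proof is complete. \qed

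\section{Evaluation on Greek letter elements}\label{sec-greek}

In this section we compute $\wt\lambda$ on homotopy classes which factor through a high suspension of a type $n$ complex, and prove (\ref{thm-greek}).

\subsection{Symbols}

Let $Z$ be a spectrum with $L_{n-1}Z=0$. Every map $z\colon Z\to E$ lifts uniquely up to homotopy to $M_nE$. Given $i\colon S^d\to Z$, the \textbf{symbol}
$$\langle z,i\rangle\in\pi_dM_nE$$
is the restriction of this lift along $i$. It is additive in $z$. We use the same notation for based spaces, by passing to suspension spectra.

\begin{prop}\label{prop-evaluate}
Let $Z'$ be a connected finite complex with $L_{n-1}\Sigma^\infty Z'=0$, and let $J\subset\cO$ be an ideal which annihilates $\wt E^0Z'$. Suppose that $x(a)^k\in JD$ for all nonzero $a\in V^*$. Put $Z=\Sigma^{2k}Z'$. Then for all based maps $i\colon S^d\to Z$ and $f\colon Z\to Q_0S^0$,
$$\wt\lambda\circ f\circ i=(-1)^np^c\,\langle f^*\iota,i\rangle .$$
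\end{prop}

\begin{proof}
Write $f^*\iota$ as an external product $\sigma^kz'$, with $z'\in\wt E^0Z'$. Since $\psi_A$ is a natural ring homomorphism,
$$\psi_A(f^*\iota)=\psi_A(\sigma)^k\,\psi_A(z').$$
If $A\neq0$, then $\psi_A(\sigma)^k\in JD\cdot\sigma^k$ by (\ref{lemma-psi})(b). The element $\psi_A(z')$ lies in $D\otimes\wt E^0Z'$, which is killed by $J$. So $\psi_A(f^*\iota)=0$.

Only the term $j=0$ of $\Theta$ remains, and (\ref{thm-lift}) gives $f^*\lambda=(-1)^np^cf^*\iota$. Now $\wt\lambda\circ f$ is a lift of $f^*\lambda$ to $M_nE$, and such lifts are unique.
\end{proof}

\subsection{Moore towers}

Fix a Moore tower as in \S\ref{subsec-greek}. Let $J_k\subset\cO$ be generated by the first $k$ terms of the sequence $p^{e_0},u_1^{e_1},\dots,u_{n-1}^{e_{n-1}}$, and put $J=J_n$. Then $E_*F_k=E_*/J_k$ for $k\leq n$, generated by the bottom cell.

\begin{lemma}\label{lemma-order}
The module $E^*F_n$ is free of rank one over $E^*/J$, generated by the projection to the top cell. If $z$ is any homogeneous generator and $i$ is the inclusion of the bottom cell, then $\langle z,i\rangle$ has order exactly $p^{e_0}$.
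\end{lemma}

\begin{proof}
Each $J_k$ is generated by a regular sequence, so the universal coefficient spectral sequence collapses. Up to a shift it gives
$$E^*F_k\cong\Ext^k_{E_*}(E_*/J_k,E_*)\cong E^*/J_k .$$
For $k<n$, the map $w_k$ acts on this module by $v_k^{e_k}$, which is injective. So the connecting map $F_{k+1}\to\Sigma^{e_k|v_k|+1}F_k$ is surjective in $E$-cohomology. The projection to the top cell is the composite of these connecting maps, which proves the first statement. In particular $z$ has order $p^{e_0}$, and so does its unique lift.

Since $\pi_*M_nE$ is injective, $(M_nE)^*F_n=\Hom_{E_*}(E_*/J,\pi_*M_nE)$. Restriction along $i$ is evaluation at $1$, which is injective.
\end{proof}

To treat small values of $t$ we need to know that $e_n$ is large compared with the other exponents. Conditions of this kind on invariant sequences are well known \cite{tsukada}; we include the short proof.

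\begin{lemma}\label{lemma-exponents}
There is a power $b\geq1$ of $p$ such that $bp^{e_0-1}$ divides $e_n$, and $e_i\leq b$ for $1\leq i<n$.
\end{lemma}

\begin{proof}
Write $\eta_R(v_n)=v_n+q$. For degree reasons $q$ does not involve $v_n$. By \cite[\S4.3]{ravenel},
$$q\equiv\sum_{i=0}^{n-1}v_it_{n-i}^{p^i}\mod(p,v_1,v_2,\dots)^2 .$$
Let $P=(BP_*F_n)[t_1,t_2,\dots]$. This ring is free as a $\Z/p^{e_0}$-module, and is polynomial in $v_n$. Since $w_n$ induces a map of comodules, $(v_n+q)^{e_n}=v_n^{e_n}$ in $P$. Comparing powers of $v_n$, we find that
$$\binom{e_n}jq^j=0\quad\text{in $P$, for }1\leq j\leq e_n .$$

Let $p^a$ be the largest power of $p$ dividing $e_n$. The coefficient of $t_n$ in $q$ is $p$ times a unit, so the case $j=1$ gives $a+1\geq e_0$. Put $b=p^{a-e_0+1}$.

The integer $\binom{e_n}b$ has $p$-adic valuation $e_0-1$. So the case $j=b$ gives $q^b=0$ in $P/p$. Fix $i$ with $1\leq i<n$, and map to $\F_p[v_i,t_1,t_2,\dots]/(v_i^{e_i})$ by sending the other $v$'s to zero. There $q$ is $v_it_{n-i}^{p^i}$ plus a multiple of $v_i^2$. Hence $q^b=0$ forces $b\geq e_i$.
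\end{proof}

\subsection{Proof of (\ref{thm-greek})}

The element $\alpha_t$ lies in the stem $d=2te_n(p^n-1)-N$. It is the restriction to the bottom cell of the composite
$$f\colon\Sigma^dF_n\xrightarrow{w_n^t}\Sigma^{-N}F_n\to S^0 .$$
The spectrum $\Sigma^{N+2}F_n$ has cells in dimensions $N+2$ through $2N+2$. By the Freudenthal theorem it is the suspension spectrum of a simply connected finite complex $Z'$, and its bottom cell is given by a map of spaces. Thus $\Sigma^dF_n$ is the suspension spectrum of $Z=\Sigma^{2k}Z'$, where
$$k=te_n(p^n-1)-N-1,$$
once we know that $k\geq0$.

Take $b$ as in (\ref{lemma-exponents}). Then
$$N+1\leq n+1+2b\Bigl(\frac{p^n-1}{p-1}-n\Bigr)\leq2b(p^n-1).$$
Since $e_0\geq4$, we have $p^{e_0-1}-2\geq e_0$. Therefore
$$k\geq(p^n-1)\,b\,(p^{e_0-1}-2)\geq(p^n-1)\,b\,e_0 .$$
If $y\in\m D$, then $y^b\in JD+pD$, because $b$ is a power of $p$ and $b\geq e_i$ for $1\leq i<n$. Hence $y^{be_0}\in JD$. By \eqref{eq-nilpotent} it follows that $x(a)^k\in JD$ for every $a\neq0$.

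We may now apply (\ref{prop-evaluate}) to the adjoint $f\colon Z\to Q_0S^0$. It gives
$$\wt\lambda_*(\alpha_t)=(-1)^np^c\,\langle f^*\iota,i\rangle .$$
The map $w_n$ is an $E$-equivalence, so $f^*\iota$ generates $\wt E^*Z$. By (\ref{lemma-order}), $\wt\lambda_*(\alpha_t)$ has order exactly $p^{e_0-c}$.

Finally, $M_nE$ is an $E$-module, so $\wt\lambda$ extends to a map $E\sm Q_0S^0\to M_nE$. Thus $\wt\lambda_*$ factors through $h_E$, and $h_E(\alpha_t)$ has order at least $p^{e_0-c}$. \qed

\section{The units spectrum and the bound on filtration}\label{sec-units}

In this section we prove (\ref{thm-main})(b), and then deduce (\ref{thm-main})(a).

Write $T(k)$ for the telescope of a $v_k$-self map of a type $k$ complex. Let $L_k^f$ be localization with respect to $T(0)\vee\dots\vee T(k)$, and let $M_k^f$ be the fiber of $L_k^f\to L_{k-1}^f$. Both functors are given by smashing with their value on $S$, and $M_k^f$ inverts $T(k)$-equivalences. For $k\geq1$ there is a Bousfield--Kuhn functor $\Phi_k$ from based spaces to spectra. It depends only on the basepoint component, and $\Phi_k\Oi\simeq L_{T(k)}$. For these facts see \cite{bousfield}, \cite{kuhn-guide}.

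\subsection{The chromatic layers of the units}

Let $R$ be a commutative $E$-algebra, and let $G$ be the $p$-localization of $\gl_1R$. The basepoint components of $\Oi G$ and $\Oi R$ are equivalent. Call a spectrum $Y$ \textbf{$MU$-injective} if the unit map $Y\to MU\sm Y$ has a retraction. All $E$-modules and all rational spectra are $MU$-injective.

\begin{lemma}\label{lemma-layers}
The spectrum $L_n^fG$ has a finite filtration with $n+1$ layers, each of which is $MU$-injective and $L_n$-local.
\end{lemma}

\begin{proof}
The layers of the tower $L_n^fG\to\dots\to L_0^fG$ are the rational spectrum $L_0^fG$ and the spectra $M_k^fG$ for $1\leq k\leq n$. We have
$$M_k^fG\simeq M_k^f\Phi_k\Oi G\simeq M_k^f\Phi_k\Oi R\simeq R\sm M_k^fS,$$
and the last spectrum is an $E$-module.
\end{proof}

\begin{lemma}\label{lemma-injective}
There is an integer $d_0\geq1$, depending only on $p$ and $n$, such that $\pi_dG\to\pi_dL_n^fG$ is injective for $d\geq d_0$.
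\end{lemma}

\begin{proof}
Fix one Moore tower. Choose $d_0\geq1$ so that $\Sigma^{d_0}F_{n+1}$ is the suspension spectrum of a connected space. Let $C$ be the fiber of $G\to L_n^fG$. We show by descending induction on $k$ that $[\Sigma^dF_k,C]=0$ for all $d\geq d_0$. The case $k=0$ proves the lemma.

For $d\geq d_0$, maps out of $\Sigma^dF_{n+1}$ depend only on the basepoint component of the zeroth space of the target. Since $F_{n+1}$ is $E$-acyclic,
$$[\Sigma^dF_{n+1},G]\cong[\Sigma^dF_{n+1},R]=0 .$$
There are no essential maps from any suspension of $F_{n+1}$ to $L_n^fG$. This gives the case $k=n+1$.

Assume the claim for $k+1$. Then composition with $w_k$ is injective on $[\Sigma^dF_k,C]$ for every $d\geq d_0$. The colimit of these maps is a homotopy group of the smash product of $C$ with the telescope of the dual of $w_k$. It vanishes, since $C$ is $T(k)$-acyclic. This gives the claim for $k$.
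\end{proof}

\subsection{Proof of (\ref{thm-main})(b)}

Let $R=E\sm\Sigma^\infty_+\Oi X$. The functor $\Sigma^\infty_+\Oi$ from connective spectra to commutative ring spectra is left adjoint to $\gl_1$ \cite{abghr}. So the ring map $\Sigma^\infty_+\Oi X\to R$ gives a map of spectra $X\to\gl_1R\to G$. For $d>0$, the induced map
$$\pi_dX\to\pi_dG\cong\pi_dR=E_d(\Oi X)$$
is $h_E$. By (\ref{lemma-injective}), for $d\geq d_0$ it has the same kernel as the map induced by $X\to L_n^fG$.

By (\ref{lemma-layers}), $L_n^fG$ is $L_n$-local. So this kernel contains every element which vanishes in $\pi_dL_nX$.

Let $I$ be the fiber of $S\to MU$. If $Y$ is $MU$-injective, then $I\sm Y\to Y$ is null, and so every map $W\to Y$ becomes null on $I\sm W$. Applying this to the $n+1$ layers in turn shows that the composite
$$I^{\sm(n+1)}\sm X\to X\to L_n^fG$$
is null. The elements of Adams--Novikov filtration greater than $n$ are by definition those which lift to $I^{\sm(n+1)}\sm X$. \qed

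\subsection{Proof of (\ref{thm-main})(a)}\label{subsec-proof-main}

Let $E'$ be a Morava $E$-theory of height $s$. Choose a Moore tower with exponents $e_0,\dots,e_s$ such that $e_0\geq4$ and $e_0\geq r+\binom s2$, and let $\alpha_t$ be its Greek letter family. By (\ref{thm-greek}) at height $s$, the class $h_{E'}(\alpha_t)$ has order at least $p^r$. Since $h_{E'}$ factors through $h_{MU}$, so does $h_{MU}(\alpha_t)$.

The projection of $F_s$ to its top cell is a composite of $s$ maps which are zero in $BP$-homology. By the geometric boundary theorem \cite[2.3.4]{ravenel}, $\alpha_t$ has filtration at least $s$. For large $t$, part (b) at height $s$ shows that the filtration is exactly $s$.

Now suppose that $s\leq n$. The ring $\pi_*(E'\sm E)$ is flat over $E'_*$, because $E$ is Landweber exact. It is faithfully flat, because $E'_*$ is a graded local ring and $K(s)\sm E\neq0$. Hence $E'_*Y\to(E'\sm E)_*Y$ is injective for every space $Y$, and $h_{E'\sm E}(\alpha_t)$ has order at least $p^r$. This class is the image of $h_E(\alpha_t)$, which therefore has order at least $p^r$ as well. \qed

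\end{document}
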